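\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\IPP}{\mathsf{IPP}}
\newcommand{\dsIPP}{\mathsf{dsIPP}}
\newcommand{\Prover}{\mathcal{P}}
\newcommand{\Verifier}{\mathcal{V}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\first}{\mathrm{first}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\protocol}[3]{\begin{figure}[ht]\centering
\fbox{\begin{minipage}{0.94\textwidth}#3\end{minipage}}
\caption{#1}\label{#2}\end{figure}}

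\begin{document}

\title{The Exponential Price of Interactive Proofs of Proximity\\ for Monotonicity and Robustness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many queries an honest prover must make in order to lower the query complexity of the verifier in an \emph{interactive proof of proximity} ($\IPP$). In known doubly-sublinear $\IPP$s, including those proposed for auditing machine learning models, the verifier makes far fewer queries than a tester and the prover makes not many more. We show that no such protocols exist for two basic properties of functions on $\{0,1\}^n$, and we determine the trade-off up to logarithmic factors.

Let $q$ and $Q$ count the queries of the verifier and of the honest prover, and fix a small constant proximity parameter. Every $\IPP$ for monotonicity of Boolean functions satisfies $q\log(Q+n)=\Omega(\sqrt n/\log^2 n)$. Every $\IPP$ for robustness, which is the Lipschitz property of three-valued functions, satisfies $q\log(Q+n)=\Omega(n/\log^2 n)$. These bounds are unconditional. They allow private coins, adaptive queries, two-sided error, and unlimited rounds and communication.

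We match both bounds for every $Q$, up to powers of $\log n$, with public-coin protocols. Thus, although both properties can be tested with $O(n)$ queries, saving the verifier a factor $n^c$ costs the prover $\exp(\widetilde\Theta(n^c))$ queries.
\end{abstract}

\section{Introduction}

In an interactive proof of proximity ($\IPP$)~\cite{EKR04,RVW13}, a verifier with query access to a large object talks to an untrusted prover and decides whether the object has a property or is far from having it. If the prover may read the whole object, a constant number of verifier queries always suffices: the prover sends the object and the verifier spot-checks it. Amir, Goldreich, and Rothblum~\cite{AGR25} asked what can be done when the honest prover is also limited. In their \emph{doubly-sublinear} $\IPP$s ($\dsIPP$s), the verifier should make far fewer queries than a tester, and the prover not many more.

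This question is central to model evaluation, where the object is the table of a model's answers and neither party can read it. Couteau, Melissaris, and Paris~\cite{CMP26} gave query-optimal $\dsIPP$s for the average of an evaluation rule. For tolerance gap $g$, the model owner performs $O(1/g^2)$ evaluations and the auditor only $O(1/g)$. They also point out that this certifies robustness to a random perturbation, and not to every permitted one.

We consider the next class of claims, those that constrain a model on \emph{all} pairs of neighboring inputs. For the two most basic such claims, we show that the verifier's savings are only logarithmic in the prover's effort (Sections~\ref{sec:robust} and~\ref{sec:mono}). We then draw the consequences for auditing (Section~\ref{sec:app}).

\subsection{Our Focus: dsIPPs for Worst-Case Criteria}

\paragraph{Our Setting.} Both parties have query access to the same function on $\{0,1\}^n$, and distance is measured under the uniform distribution. This is the most favorable access model of~\cite{CMP26}: the input distribution is known, the parties choose the inputs, and their evaluations agree. We write $q$ for the verifier's query complexity and $Q$ for the honest prover's.

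\paragraph{Two Criteria.} A classifier $\theta\colon\{0,1\}^n\to\{-1,0,1\}$, where $0$ means abstention, is \emph{robust} if changing one input bit never turns $1$ into $-1$. Equivalently, $\theta$ is $1$-Lipschitz. At constant distance, testing this takes $\Theta(n)$ queries~\cite{JR13}.

A classifier $f\colon\{0,1\}^n\to\{0,1\}$ is \emph{monotone} if raising an input bit never lowers the output. This is among the most studied properties in testing~\cite{GGLRS00}, and it can be tested with $\widetilde O(\sqrt n)$ queries~\cite{KMS18}. A prover making $2^{\widetilde O(\sqrt n)}$ queries can learn the function~\cite{BT96}, after which the verifier needs only $O(1)$ queries. This leaves an exponentially wide range open.
\begin{quote}
\emph{Can a prover making polynomially many queries help the verifier with these properties? If not, how many queries does it need?}
\end{quote}

\subsection{Overview of Results}

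Our main results are the two lower bounds below. The protocols show that their dependence on $Q$ is right over the whole range; see Table~\ref{tab}.

\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\toprule
& Tester & Lower bound on $q$ & Upper bound on $q$\\
\midrule
Robustness & $O(n)$~\cite{JR13} & $\Omega\bigl(n/(k\log^2 n)\bigr)$ & $O(n/k)$\\
Monotonicity & $\widetilde O(\sqrt n)$~\cite{KMS18} & $\Omega\bigl(\sqrt n/(k\log^2 n)\bigr)$ & $O\bigl(\sqrt n\log^3 n/k+\log n\bigr)$\\
\bottomrule
\end{tabular}
\caption{Verifier queries at a small constant distance when the honest prover makes $Q=2^k$ queries, for $60\log^2 n\le k\le n$.}
\label{tab}
\end{table}

\subsubsection{Robustness}

\begin{theorem}[Informal version of Theorems~\ref{thm:rob-ub} and~\ref{thm:core}]
At a sufficiently small constant distance, every $\IPP$ for robustness satisfies $q\log(Q+n)=\Omega(n/\log^2 n)$. For every $Q\geq2$, some $\IPP$ achieves $q=\widetilde O(1+n/\log Q)$.
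\end{theorem}

The usual hard instances for testers are of little use here. They hide a bad direction inside a simple structure, such as a pair of parities, and a prover can learn the structure and name the direction. We need an instance whose bad direction a cheating prover can conceal throughout an adaptive exploration of exponential size.

Our yes-instance is a rounded Gaussian field whose correlations decay over polylogarithmic distances. Our no-instance picks a secret direction $s$ and uses two independent fields, one where $x_s=0$ and one where $x_s=1$. Each field is a weighted sum of many independent variables. The cheating prover runs the honest prover, and whenever one of these variables is first needed, it takes that variable from one of the two fields. The honest prover therefore sees a single field with the right distribution.

The choice is made by a vote that decodes the bit $x_s$ from the list of queries made so far. For each queried point, the vote is reliable in all but $O(\log^2 n\cdot\log(Q+n))$ directions. Since the transcript hides $s$, the verifier is unlikely to check a point where the vote failed. The prover does not see the verifier's queries, and we handle this by a measure-preserving change of variables.

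\subsubsection{Monotonicity}

\begin{theorem}[Informal version of Theorems~\ref{thm:mono-ub} and~\ref{thm:mono-lb}]
At a sufficiently small constant distance, every $\IPP$ for monotonicity satisfies $q\log(Q+n)=\Omega(\sqrt n/\log^2 n)$. For every $Q\geq2$, some $\IPP$ achieves $q=\widetilde O(1+\sqrt n/\log Q)$.
\end{theorem}

The lower bound is a reduction from robustness in dimension $m=\lfloor\sqrt n\rfloor$. A robust function defines a monotone function on the two middle layers of the $m$-cube. These layers have measure only $\Theta(1/\sqrt m)$. We therefore split the input into $m$ blocks and use a monotone selector that, on a constant fraction of inputs, outputs the value of one block lying in the middle layers.

In the protocol, the prover labels a sample from a random subcube. The verifier uses the labels to reconstruct a smoothed version of the function on that subcube. We show that smoothing preserves the distance to monotonicity that the subcube inherits, and that changing the reconstruction requires lying about proportionally many labels.

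\subsection{Applications}

A quadratic saving for the auditor, which is cheap for averages, requires $\exp(\widetilde\Omega(n^{1/4}))$ model queries for monotonicity and $\exp(\widetilde\Omega(\sqrt n))$ for robustness. With a polynomial prover, the auditor can gain only a polylogarithmic factor over the known testers. Section~\ref{sec:app} gives the precise statements.

\subsection{Discussion and Perspectives}

\paragraph{What the bounds cover.} The lower bounds allow arbitrary computation and communication, and they apply to tolerant $\IPP$s as a special case. They concern honest provers that learn about the function through queries. They say nothing about proofs that use the weights of a model.

\paragraph{Perspectives.} Our trade-offs are tight in the number of queries only. The protocols send all of the prover's answers, and the verifier for monotonicity runs in exponential time. We leave open whether both costs can be made polynomial in $n$. We also leave open the exact logarithmic factors and the optimal dependence on the proximity parameter.

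\subsection{Further Related Work}

\paragraph{Lower bounds for proofs of proximity.} The bounds of~\cite{RVW13,KR15} trade the verifier's queries against communication. The bounds of~\cite{CMP26} on the prover come from simulating the protocol by a tester, so they cannot exceed the testing complexity. Closest in spirit to our work, Herman and Rothblum~\cite{HR25} show that for several natural properties of \emph{distributions}, a verifier that beats the tester needs a prover drawing linearly many samples. Our parties choose their queries adaptively, and our gap between testing and proving is exponential. We know of no earlier gap of this size for a natural property.

\paragraph{Monotonicity testing.} Our selector adapts Talagrand's random DNF~\cite{Tal96} as used in~\cite{BB16,CWX17}. A single global secret direction appears in the $\Omega(n^{1/2-c})$ bound for adaptive testers in~\cite{CCCPS25}. Testers are the case $Q=0$ of our model, where Theorem~\ref{thm:mono-lb} gives $\Omega(\sqrt n/\log^3 n)$.

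\paragraph{Distance approximation.} Pallavoor, Raskhodnikova, and Waingarten~\cite{PRW22} show that a nonadaptive $n^{1/2-c}$-approximation of the distance to monotonicity needs $2^{n^c}$ queries. This has the same shape as our trade-off, but it concerns corruptions fixed in advance and nonadaptive algorithms. Fattal and Ron~\cite{FR10} obtain an $n/k$-approximation in time exponential in $k$; our protocol for robustness has the same kind of trade-off.

\paragraph{Tools.} The protocol for monotonicity combines spot-checking, the low-degree algorithm~\cite{LMN93}, and the directed Talagrand inequality of~\cite{KMS18,PRW22}. The link between that inequality and flows is discussed in~\cite{CS24}, and a real-valued version that loses $\sqrt{\log n}$, as ours does, appears in~\cite{CCRSW25}. The random patterns in our lower bound are the bit-sampling hashes of~\cite{IM98}.

\section{Preliminaries}

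\subsection{Notation and Definitions}

We write $\log$ for the base-two logarithm and assume that the dimension exceeds a suitable absolute constant. Tildes hide powers of $\log n$. Expectations and norms over a cube refer to the uniform distribution.

Let $d(x,y)$ be the Hamming distance and $B(x)=\{y:d(x,y)\le1\}$. An \emph{$i$-edge} is a pair $(x,x')$ that differs only in coordinate $i$, with $x_i=0$ and $x'_i=1$. A Boolean function $f$ \emph{violates} this edge if $f(x)>f(x')$. A function is \emph{$\eps$-far} from a property if it differs from every function with the property on more than an $\eps$ fraction of the inputs. We write $\dist(f)$ for the relative Hamming distance from $f$ to the monotone Boolean functions, and $\dist_1(F)$ for the $L_1$ distance from a real function $F$ to the monotone real functions.

Let $\chi_A(x)=(-1)^{\sum_{i\in A}x_i}$. The operator $T_\delta$ averages a function over resampling each coordinate independently with probability $\delta$. It multiplies $\chi_A$ by $(1-\delta)^{|A|}$, preserves monotonicity, and does not increase $\|\cdot\|_\infty$.

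Section~\ref{sec:mono-protocol} uses three known facts.
\begin{enumerate}[label=(F\arabic*)]
\item For monotone Boolean $f$, we have $\sum_i\Pr_x[f(x)\ne f(x\oplus e_i)]\le\sqrt n$~\cite{OD14}.
\item Let $\mathcal H$ be a finite class of real functions and $\psi$ a $1$-Lipschitz function. For independent uniform points $y_j$ and signs $\xi_j$, symmetrization and contraction~\cite[Chapter~26]{SB14} give
\[
\E\max_{H\in\mathcal H}\Bigl(\frac1S\sum_{j=1}^S\psi(H(y_j))-\E\,\psi(H)\Bigr)\le2\,\E\max_{H\in\mathcal H}\frac1S\sum_{j=1}^S\xi_jH(y_j).
\]
\item There is $c_0>0$ with the following property. Assign each edge violated by a Boolean function $f$ to one of its endpoints, and let $I(x)$ count the edges assigned to $x$. Then $\E_x\sqrt{I(x)}\ge c_0\,\dist(f)$. This is~\cite[Theorem~1.9]{KMS18} as sharpened in~\cite{PRW22}.
\end{enumerate}

\subsection{Interactive Proofs of Proximity}

\begin{definition}
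An \emph{$\eps$-$\IPP$} for a property consists of a randomized verifier $\Verifier$ and a randomized honest prover $\Prover$, both with query access to the input function, such that the following hold.
\begin{itemize}
\item \emph{Completeness.} If the input has the property, then $\Verifier$ accepts with probability at least $2/3$ when talking to $\Prover$.
\item \emph{Soundness.} If the input is $\eps$-far from the property, then $\Verifier$ accepts with probability at most $1/3$ when talking to any strategy $\Prover^*$. The strategy may depend arbitrarily on the input.
\end{itemize}
The verifier makes at most $q$ queries. The honest prover makes at most $Q$ queries on inputs with the property. A prover sees only the verifier's messages, and not its coins or queries.
\end{definition}

By cutting off a party that exceeds its budget, we may assume that the bounds $q$ and $Q$ hold in every execution. Sequential repetition with a majority vote reduces both errors to any positive constant, and multiplies $q$ and $Q$ by a constant.

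\section{Near-Optimal dsIPP for Robustness}
\label{sec:robust}

\subsection{The Subcube Protocol}

\protocol{The Subcube protocol.}{fig:subcube}{
\emph{Query access input:} $\theta\colon\{0,1\}^n\to\{-1,0,1\}$.\\
\emph{Parameters:} $\eps\in(0,1)$, $k\in\{1,\dots,n\}$, and $q=\lceil4n/(\eps k)\rceil$.
\begin{enumerate}[itemsep=2pt]
\item $\Verifier\to\Prover$: send $q$ independent uniformly random subcubes of dimension $k$.
\item $\Prover\to\Verifier$: send the table of $\theta$ on each subcube.
\item $\Verifier$: query $\theta$ at one uniform point of each subcube. Accept if every table is robust and agrees with the queried value.
\end{enumerate}}

\begin{theorem}[Upper bound for robustness]
\label{thm:rob-ub}
The protocol in Figure~\ref{fig:subcube} is an $\eps$-$\IPP$ for robustness with $q=O(n/(\eps k))$ and $Q=q2^k$.
\end{theorem}

\begin{proof}
\textbf{Completeness.} Restrictions of a robust function are robust.

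\textbf{Soundness.} Let $\theta$ be $\eps$-far from robust, and take a maximal matching $M$ among the edges whose endpoints have values $1$ and $-1$. Setting all endpoints of $M$ to $0$ makes $\theta$ robust, so $2|M|>\eps2^n$.

Let $X_j$ count the edges of $M$ inside the $j$-th subcube. A robust table is wrong in at least $X_j$ places. A fixed edge lies in the subcube with probability $(k/n)2^{k-n}$, so $\E[X_j/2^k]>\eps k/(2n)$. The verifier therefore accepts with probability at most
\[
\E\prod_j(1-X_j/2^k)\le\bigl(1-\eps k/(2n)\bigr)^q\le e^{-2}.\qedhere
\]
\end{proof}

\subsection{Optimality}

We prove the lower bound for a promise problem that also serves in Section~\ref{sec:mono}. Call an edge $(x,x')$ \emph{falling} if $\theta(x)=1$ and $\theta(x')=-1$. Set $\beta=10^{-4}/2$.

\begin{theorem}[Lower bound for robustness]
\label{thm:core}
For each $s\in[m]$, fix a nonempty set $\mathcal E_s$ of $s$-edges of $\{0,1\}^m$. Consider a protocol for functions $\theta\colon\{0,1\}^m\to\{-1,0,1\}$ that is complete on robust functions, and sound whenever, for some $s$, at least a $\beta$ fraction of $\mathcal E_s$ is falling. Then
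\[
q\log(Q+m)=\Omega(m/\log^2 m).
\]
In particular, this bound holds for every $(\beta/3)$-$\IPP$ for robustness.
\end{theorem}

The last sentence follows by letting $\mathcal E_s$ contain all $s$-edges. These edges are disjoint, so the functions in the soundness condition have distance at least $\beta/2$ from robustness.

\subsubsection{The hard instances}

Let $t$ be the least odd integer with $t\ge4\log m$, and let $\lambda=1/(8t\ln m)$.

A \emph{pattern} is a string $\zeta\in\{0,1,*\}^m$. A point \emph{matches} $\zeta$ if it agrees with every entry other than $*$. Let $\pi_x$ be the distribution of the pattern that keeps each bit of $x$ independently with probability $\lambda$ and puts $*$ elsewhere.

A \emph{site} is a tuple $z=(z_1,\dots,z_t)$ of patterns. A point \emph{covers} $z$ if it matches all $t$ patterns. Define a vector $v_x$, indexed by sites, by
\[
v_x(z)=\sqrt{\pi_x(z_1)\cdots\pi_x(z_t)}.
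\]
It is supported on the sites that $x$ covers. If $x$ and $y$ both match $\zeta$, then $\pi_x(\zeta)=\pi_y(\zeta)$. Hence
\begin{equation}
\label{eq:cov}
\langle v_x,v_y\rangle=(1-\lambda)^{t\,d(x,y)}.
\end{equation}

For every point $x$, draw independent thresholds $\tau^+_x,\tau^-_x$ with the Laplace density $u\mapsto m\,e^{-2m|u-1|}$. Given a real vector $g$ indexed by sites, put
\[
\mu^\pm_g(x)=\min_{y\in B(x)}\pm\langle g,v_y\rangle,
\qquad
\theta_g(x)=\one[\tau^+_x<\mu^+_g(x)]-\one[\tau^-_x<\mu^-_g(x)].
\]
Note that $\theta_g(x)$ depends on $g$ only through the sites covered by points of $B(x)$.

The \emph{yes-instance} is $\theta_g$, where $g$ has independent standard Gaussian entries. The \emph{no-instance} draws a uniform $s\in[m]$ and two independent such vectors $g_0,g_1$, and sets
\[
\theta^{\no}(x)=\theta_{g_{x_s}}(x).
\]

\begin{lemma}
\label{lem:instances}
The yes-instance is robust with probability at least $1-e^{-m}$. In the no-instance, with probability at least $\beta$, at least a $\beta$ fraction of $\mathcal E_s$ is falling.
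\end{lemma}

\begin{proof}
All thresholds are positive except with probability $2^{m+1}e^{-2m}/2\le e^{-m}$. Suppose they are, and let $\theta_g(x)=1$. Then $\langle g,v_y\rangle>0$ for every $y\in B(x)$. So $\mu^-_g(y)<0$, and $\theta_g(y)\ne-1$.

For neighbors $x,y$, equation~\eqref{eq:cov} shows that $\langle g,v_x-v_y\rangle$ has variance at most $2\lambda t=1/(4\ln m)$. Its absolute value exceeds $1$ with probability at most $2/m^2$. Also $\Pr[\langle g,v_x\rangle>2]>0.022$. So with probability at least $0.022-2/m$, we have $\mu^+_g(x)>1$ and $\mu^-_g(x)<0$. If in addition $\tau^+_x<1$ and $\tau^-_x>0$, then $\theta_g(x)=1$. Thus $\Pr[\theta_g(x)=1]\ge1/100$, and by symmetry the same holds for the value $-1$.

Given $s$, the values of $\theta^{\no}$ at the endpoints of an $s$-edge are independent. The fraction of falling edges in $\mathcal E_s$ therefore has mean at least $10^{-4}=2\beta$. As it lies in $[0,1]$, it is at least $\beta$ with probability at least $\beta$.
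\end{proof}

\subsubsection{The cheating prover}

Let $L$ be a finite list of points. For a pattern $\zeta$ matched by some point of $L$, let $\first_L(\zeta)$ be the earliest such point. For a site $z$ covered by some point of $L$, define the \emph{vote}
\[
\sigma_{L,s}(z)=\mathrm{majority}\bigl(\first_L(z_1)_s,\dots,\first_L(z_t)_s\bigr).
\]
Set $\sigma_{L,s}(z)=0$ for all other sites. Votes are \emph{permanent}: once a site is covered, appending points to $L$ does not change its vote.

\begin{lemma}[Votes are reliable in most directions]
\label{lem:vote}
Let $L$ have length at most $J$ and contain all of $B(y)$. For all but $100(1+\ln J)/\lambda$ directions $s$, every $x\in B(y)$ satisfies
\begin{equation}
\label{eq:reliable}
\sum_{z\,:\,\sigma_{L,s}(z)\ne y_s}v_x(z)^2\le m^{-8}.
\end{equation}
\end{lemma}

\begin{proof}
Draw $\zeta\sim\pi_y$. A point at distance more than $r$ from $y$ matches $\zeta$ with probability at most $e^{-\lambda r}$. Hence
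\[
\sum_{s}\Pr[\first_L(\zeta)_s\ne y_s]=\E\,d(\first_L(\zeta),y)\le\int_0^\infty\min\{1,Je^{-\lambda r}\}\,dr=\frac{1+\ln J}{\lambda}.
\]
So all but $100(1+\ln J)/\lambda$ terms of the first sum are at most $1/100$.

Fix such a direction $s$, and let $x\in B(y)$. The total variation distance between $\pi_x$ and $\pi_y$ is at most $\lambda$. So for $\zeta\sim\pi_x$, we have $\first_L(\zeta)_s\ne y_s$ with probability at most $1/100+\lambda\le1/64$. The left side of~\eqref{eq:reliable} is the probability that this happens for a majority of $t$ independent patterns. It is at most $2^t64^{-t/2}=4^{-t}\le m^{-8}$.
\end{proof}

The cheating prover $\Prover^*$ knows $s,g_0,g_1$ and the thresholds. It runs the honest prover $\Prover$ and forwards its messages. When $\Prover$ makes its $j$-th query $x^j$, let $L_j$ be the list $B(x^1),\dots,B(x^j)$, with each ball in lexicographic order. The cheating prover answers $\theta_{g^*}(x^j)$, where
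\[
g^*(z)=g_{\sigma_{L_j,s}(z)}(z).
\]

\begin{proposition}[Simulation]
\label{prop:sim}
Suppose that $1\le q\le m$, and let $J=(m+1)(Q+q)$. Let $p_{\mathrm{yes}}$ be the probability that $\Verifier$ accepts the yes-instance when talking to $\Prover$. Let $p_{\no}$ be the probability that it accepts the no-instance when talking to $\Prover^*$. Then
\[
p_{\no}\ge p_{\mathrm{yes}}-\frac{100q(1+\ln J)}{\lambda m}-\frac5m.
\]
\end{proposition}

\begin{proof}
To any execution we associate a list $L$ of length at most $J$. It contains the balls around the queries of $\Prover$, in order, \emph{followed by} the balls around the queries of $\Verifier$. Every $L_j$ is a prefix of $L$. We write $\sigma=\sigma_{L,s}$.

The \emph{real experiment} is the one defining $p_{\no}$. In the \emph{ideal experiment}, we draw $s$, the thresholds, the parties' coins, and two standard Gaussian vectors $g,\tilde g$, all independently. We run $\Prover$ and $\Verifier$ on $\theta_g$. Afterwards we define $g_0,g_1$ by
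\begin{equation}
\label{eq:swap}
g_{\sigma(z)}(z)=g(z),\qquad g_{1-\sigma(z)}(z)=\tilde g(z).
\end{equation}
Call the ideal execution \emph{faithful} if $\theta_{g_{y_s}}(y)=\theta_g(y)$ for every query $y$ of the verifier. Steps 1--3 show that it is faithful with high probability. Step 4 compares the two experiments.

For a point $x$ and a bit $b$, put
\[
W(x,b)=\sum_{z\,:\,\sigma(z)\ne b}v_x(z)^2,
\qquad
\Delta(x,b)=\sum_{z\,:\,\sigma(z)\ne b}v_x(z)\bigl(g(z)-\tilde g(z)\bigr).
\]
By~\eqref{eq:swap}, we have $\Delta(x,b)=\langle g-g_b,v_x\rangle$.

\medskip
\textbf{Step 1: the secret direction is reliable.} The ideal execution and its list $L$ are independent of $s$. By Lemma~\ref{lem:vote} and a union bound, except with probability $100q(1+\ln J)/(\lambda m)$,
\begin{equation}
\label{eq:E1}
W(x,y_s)\le m^{-8}\quad\text{for every verifier query $y$ and every $x\in B(y)$.}
\end{equation}

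\textbf{Step 2: the fields nearly agree.} We claim that, except with probability $1/m$,
\begin{equation}
\label{eq:E2}
W(x,b)\le m^{-8}\ \Longrightarrow\ |\Delta(x,b)|\le m^{-3}\quad\text{for all $x$ and $b$.}
\end{equation}
Fix $s$, the thresholds, and the coins. For $a\in\{-1,0,1\}^q$, consider the variant of the ideal experiment in which the verifier's $j$-th query receives the answer $a_j$. For every $(g,\tilde g)$, the ideal execution coincides with one of these $3^q$ variants. It is therefore enough to bound the failure probability in each variant.

In a variant, only the prover's queries depend directly on $g$. Reveal the pairs $(g(z),\tilde g(z))$ one at a time. When the prover queries $x^j$, reveal the pairs of the new sites covered by $B(x^j)$. After the execution ends, reveal all remaining pairs. Since votes are permanent, both the next site $z$ and its vote $\sigma(z)$ are determined by the pairs already revealed.

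Fix $x$ and $b$, and let $\Delta_i,W_i$ be the partial sums over the first $i$ revealed sites. Each new difference $g(z)-\tilde g(z)$ is a centered Gaussian of variance $2$, independent of the past. So $\exp(\kappa\Delta_i-\kappa^2W_i)$ is a martingale of mean $1$ for every real $\kappa$. Markov's inequality with $\kappa=\pm m^5/2$ gives
\[
\Pr\bigl[W(x,b)\le m^{-8}\text{ and }|\Delta(x,b)|>m^{-3}\bigr]\le2e^{-m^2/4}.
\]
A union bound over $a,x,b$ gives $3^q2^{m+2}e^{-m^2/4}\le1/m$, as claimed.

\medskip
\textbf{Step 3: the rounded values agree.} Define the \emph{record} of the ideal execution to be the sequence of all queried points $x$, each with its two bits $\one[\tau^\pm_x<\mu^\pm_g(x)]$. Condition on $s,g,\tilde g$, the coins, and the record. These determine $L$, $g_0$, $g_1$, and whether~\eqref{eq:E1} and~\eqref{eq:E2} hold. Suppose both hold. Then every verifier query $y$ satisfies
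\[
\bigl|\mu^\pm_{g_{y_s}}(y)-\mu^\pm_g(y)\bigr|\le m^{-3}.
\]
So the execution is faithful unless one of the verifier's at most $2q$ thresholds $\tau^\pm_y$ lies within $m^{-3}$ of $\mu^\pm_g(y)$.

The execution depends on the thresholds only through the recorded bits. The conditioning therefore restricts each threshold $\tau^\pm_x$ at a queried point to one side of $\mu^\pm_g(x)$, and imposes nothing else. If $\Psi$ is the distribution function of a threshold, then $\ln\Psi$ and $\ln(1-\Psi)$ are $2m$-Lipschitz. Hence a threshold restricted to a half-line lies within $m^{-3}$ of its endpoint with probability at most $2m\cdot m^{-3}$. The total is at most $4q/m^2\le4/m$.

\medskip
\textbf{Step 4: change of variables.} It remains to show that
\begin{equation}
\label{eq:inject}
p_{\no}\ge\Pr[\text{the ideal execution is faithful and accepts}].
\end{equation}
Fix $s$, the thresholds, and the coins, and use the same coins in both experiments. For a Boolean function $\omega$ on sites, let $A_\omega$ be the set of pairs $(g,\tilde g)$ whose ideal execution is faithful, accepts, and has $\sigma=\omega$. Let $A'_\omega$ be the set of pairs $(g_0,g_1)$ whose real execution accepts and has $\sigma=\omega$. The sets $A'_\omega$ are disjoint.

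Take $(g,\tilde g)\in A_\omega$, and define $(g_0,g_1)$ by~\eqref{eq:swap}. We show by induction on its steps that the real execution on $(g_0,g_1)$ equals the ideal one. A verifier query receives the same answer by faithfulness. For a prover query $x^j$, the list $L_j$ is a prefix of the ideal list $L$. By permanence, every site covered by $B(x^j)$ has
\[
g^*(z)=g_{\sigma_{L_j,s}(z)}(z)=g_{\omega(z)}(z)=g(z).
\]
So this query also receives the same answer. It follows that $(g_0,g_1)\in A'_\omega$.

For fixed $\omega$, the map~\eqref{eq:swap} swaps a fixed set of coordinate pairs, so it preserves Gaussian measure. Thus $\Pr[A'_\omega]\ge\Pr[A_\omega]$. Summing over $\omega$ and averaging over the fixed choices proves~\eqref{eq:inject}, and with it the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Reduce both errors to $\eta=\beta/10$ by repetition. Clearly $q\ge1$, and we may assume $q\le m$, since otherwise there is nothing to prove. For each fixed choice of $s,g_0,g_1$ and the thresholds, $\Prover^*$ is a legal strategy for the resulting input. Lemma~\ref{lem:instances} therefore gives
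\[
p_{\mathrm{yes}}\ge1-\eta-e^{-m},\qquad p_{\no}\le1-\beta(1-\eta).
\]
By Proposition~\ref{prop:sim}, we get $100q(1+\ln J)/(\lambda m)\ge\beta/2$. Finally, $1/\lambda=O(\log^2m)$ and $\ln J=O(\log(Q+m))$.
\end{proof}

\section{Near-Optimal dsIPP for Monotonicity}
\label{sec:mono}

\subsection{The Restrict-And-Smooth Protocol}
\label{sec:mono-protocol}

Let $1/n\le\eps<1$ and $k\ge60\log^2n$. For a large absolute constant $C_1$, set
\[
\delta=\max\Bigl\{\frac{30\log^2n}{k},\frac{\eps}{100\sqrt n}\Bigr\},\qquad
p=\frac{\eps}{100\delta\sqrt n},\qquad
\ell=\Bigl\lceil\frac{C_1\log n}{p\eps}\Bigr\rceil,
\]
\[
\gamma=n^{-10},\qquad D=\lceil\ln(1/\gamma)/\delta\rceil,\qquad S=(n+1)^D/\gamma^2.
\]
Then $\delta\le1/2$, $p\le1$, $p\eps\ge n^{-3}$, and $\ell\le n^3$.

A \emph{random subcube} $C$ has a set $R$ of free coordinates, each included independently with probability $p$, and uniform values on the other coordinates. Write $u_C=T_\delta(f|_C)$. Given points $y^1,\dots,y^S\in C$ and labels $a\in\mathbb R^S$, define the function
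\[
\widehat u_a=\sum_{A\subseteq R,\ |A|\le D}(1-\delta)^{|A|}\Bigl(\frac1S\sum_{j=1}^Sa_j\chi_A(y^j)\Bigr)\chi_A
\]
on $C$. The sum has at most $(n+1)^D=\gamma^2S$ terms.

\protocol{The Restrict-And-Smooth protocol.}{fig:smooth}{
\emph{Query access input:} $f\colon\{0,1\}^n\to\{0,1\}$.\\
\emph{Parameters:} $\eps,k$ and the derived quantities $\delta,p,\ell,D,S$.
\begin{enumerate}[itemsep=2pt]
\item $\Verifier$: draw $\lceil4/\eps\rceil$ pairs $(x,y)$, where $x$ is uniform and $y$ resamples each bit of $x$ with probability $p\delta$. Reject if $f(x)\ne f(y)$ for some pair.
\item $\Verifier\to\Prover$: send $\ell$ independent random subcubes, each with $S$ independent uniform points in it.
\item $\Prover\to\Verifier$: for each subcube, send labels $a\in\{0,1\}^S$. The honest prover sends the values of $f$ at the points.
\item $\Verifier$: reject if $\dist_1(\widehat u_a)>n^{-5}$ for some subcube.
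\item $\Verifier$: for each subcube, check one uniformly chosen label against $f$. Accept if all checks pass.
\end{enumerate}}

\begin{theorem}[Upper bound for monotonicity]
\label{thm:mono-ub}
The protocol in Figure~\ref{fig:smooth} is an $\eps$-$\IPP$ for monotonicity with
\[
Q\le2^k\qquad\text{and}\qquad q=O\Bigl(\frac{\sqrt n\log^3n}{\eps^2k}+\frac{\log n}{\eps}\Bigr).
\]
\end{theorem}

For smaller $k$, the tester of~\cite{KMS18} already achieves $q=\widetilde O(\sqrt n/(\eps^2k))$. The proof of the theorem uses three lemmas.

A \emph{flow} $w$ gives each edge a nonnegative weight. Its \emph{energy} at $x$ is $\sum_{e\ni x}w(e)^2$. Put
\[
\dv_Rw(x)=\sum_{i\in R}(1-2x_i)\,w(\{x,x\oplus e_i\}),
\]
and omit $R$ when $R=[n]$. For every real function $F$,
\begin{equation}
\label{eq:parts}
\E[F\cdot\dv_Rw]=2^{-n}\sum_{i\in R}\ \sum_{i\text{-edges }e=(x,x')}w(e)\bigl(F(x)-F(x')\bigr).
\end{equation}

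\begin{lemma}[A flow that witnesses the distance]
\label{lem:flow}
Let $\Lambda=4\sqrt{1+\ln n}/c_0$. If $f$ is $\eps$-far from monotone, then some flow $w$ has energy at most $\Lambda^2$ at every point, $\|\dv w\|_\infty\le1$, and $\E[f\cdot\dv w]\ge\eps$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the compact convex set of flows with all energies at most $\Lambda^2$. We first show that every real function $F$ satisfies
\begin{equation}
\label{eq:minimax}
\|f-F\|_1+\max_{w\in\mathcal W}\E[F\cdot\dv w]\ge\eps.
\end{equation}
For $e=(x,x')$, let $a(e)=\max\{F(x)-F(x'),0\}$. By~\eqref{eq:parts}, the maximum in~\eqref{eq:minimax} equals $2^{-n}\max_{w\in\mathcal W}\sum_ew(e)a(e)$. By convex duality, this equals $\Lambda\min\E_x\|b^x\|$. Here $b^x$ is a vector indexed by the edges at $x$, the norm is Euclidean, and the minimum is subject to $a(e)=b^x(e)+b^{x'}(e)$ for all $e=(x,x')$.

Take an optimal family, and assign each edge to an endpoint $x$ with $b^x(e)\ge a(e)/2$. Let $a^x_1\ge a^x_2\ge\cdots$ list the values $a(e)$ of the edges assigned to $x$. The maximum in~\eqref{eq:minimax} is then at least $(\Lambda/2)\,\E_x\|a^x\|$.

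For $r\in(0,1)$, let $F_r=\one[F>r]$. An edge $e$ at $x$ is violated by $F_r$ only if $a(e)\ge|F(x)-r|$. Applying (F3) to each $F_r$ with our assignment gives
\begin{align*}
c_0\int_0^1\dist(F_r)\,dr
&\le\E_x\int_{-\infty}^{\infty}\sqrt{\#\{j:a^x_j\ge|F(x)-r|\}}\,dr\\
&=2\,\E_x\sum_ja^x_j\bigl(\sqrt j-\sqrt{j-1}\bigr)\ \le\ 2\sqrt{1+\ln n}\ \E_x\|a^x\|,
\end{align*}
where the last step is Cauchy--Schwarz. So the maximum is at least $\int_0^1\dist(F_r)\,dr$. Also $\eps\le\Pr[f\ne F_r]+\dist(F_r)$ for every $r$, and $\int_0^1\Pr[f\ne F_r]\,dr\le\|f-F\|_1$. This proves~\eqref{eq:minimax}.

The quantity $\|f-F\|_1+\E[F\cdot\dv w]$ is continuous, convex in $F$, and affine in $w$. By the minimax theorem, a single $w\in\mathcal W$ makes it at least $\eps$ for all $F$. Taking $F=f$ gives $\E[f\cdot\dv w]\ge\eps$. Letting one value $F(x)$ tend to $\pm\infty$ gives $|\dv w(x)|\le1$.
\end{proof}

\begin{lemma}[Smoothed restrictions remain far]
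\label{lem:smooth}
If $f$ is $\eps$-far from monotone and $\|T_{p\delta}f-f\|_1\le\eps/2$, then $\E_C\,\dist_1(u_C)=\Omega(p\eps/\log n)$.
\end{lemma}

\begin{proof}
Take $w$ from Lemma~\ref{lem:flow}. Since $\|\dv w\|_\infty\le1$, we have $\E[T_{p\delta}f\cdot\dv w]\ge\eps/2$.

Let $U_R$ be the function on $\{0,1\}^n$ that equals $u_C$ on each subcube $C$ with free set $R$. It is obtained from $f$ by multiplying the coefficient of $\chi_A$ by $(1-\delta)^{|A\cap R|}$. For $i\in A$, the mean of this multiplier given $i\in R$ is $(1-\delta)(1-p\delta)^{|A|-1}$. Only the sets $A\ni i$ contribute to a difference along an $i$-edge. So~\eqref{eq:parts} gives
\[
\E_R\E[U_R\cdot\dv_Rw]=p\,\frac{1-\delta}{1-p\delta}\,\E[T_{p\delta}f\cdot\dv w]\ge\frac{p\eps}4.
\]
Let $h_R$ equal, on each such subcube $C$, a monotone function closest to $u_C$ in $L_1$. We may take its values in $[0,1]$. By~\eqref{eq:parts}, we have $\E[h_R\cdot\dv_Rw]\le0$, and so
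\begin{equation}
\label{eq:gain}
\E_R\E\bigl[|U_R-h_R|\cdot|\dv_Rw|\bigr]\ge p\eps/4.
\end{equation}

For fixed $x$, the variable $\dv_Rw(x)$ is a sum of independent terms. Its mean lies in $[-1,1]$, and the squared ranges of the terms sum to at most $\Lambda^2$. Let $K=1+2\Lambda\sqrt{\ln n}=O(\log n)$. Hoeffding's inequality gives $\Pr_R[|\dv_Rw(x)|>K]\le2n^{-8}$. Moreover $|\dv_Rw|\le\Lambda\sqrt n$ and $|U_R-h_R|\le1$ always. The left side of~\eqref{eq:gain} is therefore at most $K\,\E_C\dist_1(u_C)+n^{-6}$. The lemma follows because $p\eps\ge n^{-3}$.
\end{proof}

\begin{lemma}[Stable reconstruction]
\label{lem:stable}
Fix $C$, and let $a^*$ be the true labels of its $S$ random points. Then $\E\|\widehat u_{a^*}-u_C\|_1\le2\gamma$. Moreover, there is a nonnegative function $Z$ of the points, with $\E Z\le3\gamma$, such that every $a\in\{0,1\}^S$ satisfies
\[
\|\widehat u_a-\widehat u_{a^*}\|_1\le\frac{\#\{j:a_j\ne a^*_j\}}S+Z.
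\]
\end{lemma}

\begin{proof}
Each of the at most $\gamma^2S$ empirical coefficients is unbiased and has variance at most $1/S$. The part of $u_C$ of degree above $D$ has $L_2$ norm at most $(1-\delta)^D\le\gamma$. Hence $\E\|\widehat u_{a^*}-u_C\|_2^2\le2\gamma^2$, which gives the first claim.

For $h\colon C\to\{-1,1\}$, let $H_h$ be the part of $T_\delta h$ of degree at most $D$. Put
\[
\psi(r)=\max\{|r|-1,0\},\qquad Z=\max_h\frac1S\sum_j\psi(H_h(y^j)).
\]
Choosing $h$ to be the sign of $\widehat u_a-\widehat u_{a^*}$ gives
\[
\|\widehat u_a-\widehat u_{a^*}\|_1=\frac1S\sum_j(a_j-a^*_j)H_h(y^j)\le\frac1S\sum_j|a_j-a^*_j|+Z.
\]
Since $|T_\delta h|\le1$, we have $\E\,\psi(H_h)\le\|H_h-T_\delta h\|_2\le\gamma$. Also $\|H_h\|_2\le1$. By (F2) and Cauchy--Schwarz,
\[
\E Z\le\gamma+2\Bigl(\sum_{|A|\le D}\E\Bigl(\frac1S\sum_j\xi_j\chi_A(y^j)\Bigr)^2\Bigr)^{1/2}\le3\gamma.\qedhere
\]
\end{proof}

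\begin{proof}[Proof of Theorem~\ref{thm:mono-ub}]
For a pair in Step 1, we have $\Pr[f(x)\ne f(y)]=\|T_{p\delta}f-f\|_1$. Call this quantity $\nu$.

\textbf{Completeness.} Let $f$ be monotone. Resampling one coordinate at a time and using (F1) gives $\nu\le p\delta\sqrt n/2=\eps/200$. So Step 1 rejects with probability at most $1/40$. Every $u_C$ is monotone. By Lemma~\ref{lem:stable} and Markov's inequality, Step 4 rejects with probability at most $\ell\cdot2\gamma n^5\le2/n^2$. Step 5 never rejects.

\textbf{Soundness.} Let $f$ be $\eps$-far from monotone. If $\nu>\eps/2$, then Step 1 passes with probability at most $e^{-2}$. Suppose that $\nu\le\eps/2$.

For one subcube and its points, let $\rho$ be the least fraction of wrong labels in a vector that passes Step 4. Set $\rho=1$ if no vector passes. By the triangle inequality and Lemma~\ref{lem:stable},
\[
\dist_1(u_C)\le n^{-5}+\rho+Z+\|\widehat u_{a^*}-u_C\|_1.
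\]
Taking expectations and applying Lemma~\ref{lem:smooth} gives $\E\rho=\Omega(p\eps/\log n)$. The values of $\rho$ for different subcubes are independent and do not depend on the prover. So the verifier accepts with probability at most $(1-\E\rho)^\ell$, which is below $1/3$ when $C_1$ is large.

\textbf{Complexity.} The verifier makes $\ell+O(1/\eps)$ queries, and $1/(p\eps)=100\delta\sqrt n/\eps^2$. This gives the bound on $q$. The prover makes $\ell S\le n^{23}(n+1)^D$ queries. Since $D\le7k/(30\log n)+1$, the logarithm of this number is at most $25\log n+k/2\le k$.
\end{proof}

\subsection{Optimality}

\begin{theorem}[Lower bound for monotonicity]
\label{thm:mono-lb}
There is an absolute constant $\eps_0>0$ such that every $\eps_0$-$\IPP$ for monotonicity of functions $f\colon\{0,1\}^n\to\{0,1\}$ satisfies
\[
q\log(Q+n)=\Omega(\sqrt n/\log^2n).
\]
\end{theorem}

Let $m=\lfloor\sqrt n\rfloor$. Split the first $m^2$ input bits into blocks $x^{(1)},\dots,x^{(m)}\in\{0,1\}^m$, and ignore the other bits. Let $h=\lfloor m/2\rfloor$. A block is \emph{low}, \emph{central}, or \emph{high} according to whether its Hamming weight is below $h$, in $\{h,h+1\}$, or above $h+1$.

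A \emph{term} is a sequence of $r=\lfloor\sqrt m\rfloor$ block indices, with repetitions allowed. Its \emph{score} on $x$ is
\begin{itemize}[itemsep=0pt]
\item $2$ if all its entries point to high blocks;
\item $1$ if exactly one entry points to a central block and all others point to high blocks;
\item $0$ otherwise.
\end{itemize}
Each score is a monotone function of $x$. For a list of terms, let $\Phi(x)$ be the sum of their scores.

\begin{lemma}[Selector]
\label{lem:selector}
Some list of terms satisfies $\Pr_x[\Phi(x)=1]\ge c_1$, for an absolute constant $c_1>0$.
\end{lemma}

\begin{proof}
A uniform block is high with probability $1/2-O(m^{-1/2})$ and central with probability $\Theta(m^{-1/2})$. Let $\alpha(x)$ and $\alpha'(x)$ be the fractions of high and central blocks. By Chebyshev's inequality, at least half of all $x$ satisfy
\[
|\alpha(x)-1/2|=O(m^{-1/2}),\qquad\alpha'(x)=\Theta(m^{-1/2}).
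\]
For such an $x$, a uniformly random term has score $2$ with probability $p_2=\alpha^r=\Theta(2^{-r})$. It has score $1$ with probability $p_1=r\alpha'\alpha^{r-1}=\Theta(2^{-r})$. With $2^r$ independent terms, we have $\Phi(x)=1$ with probability
\[
2^rp_1(1-p_1-p_2)^{2^r-1}=\Omega(1).
\]
Averaging over $x$ shows that a suitable list exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono-lb}]
Fix the list from Lemma~\ref{lem:selector}. When $\Phi(x)=1$, exactly one term has a nonzero score. Let $j(x)$ be the index of its central block. Given $\theta\colon\{0,1\}^m\to\{-1,0,1\}$, define a function $b_\theta$ on central blocks and a function $f_\theta$ on $\{0,1\}^n$ by
\[
b_\theta(u)=\begin{cases}\one[\theta(u)=1]&\text{if }|u|=h,\\ \one[\theta(u)\ne-1]&\text{if }|u|=h+1,\end{cases}
\qquad
f_\theta(x)=\begin{cases}0&\text{if }\Phi(x)=0,\\ b_\theta\bigl(x^{(j(x))}\bigr)&\text{if }\Phi(x)=1,\\ 1&\text{if }\Phi(x)\ge2.\end{cases}
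\]
A query to $f_\theta$ can be answered with at most one query to $\theta$.

\textbf{Completeness.} Let $\theta$ be robust. Then $b_\theta$ is monotone on the central blocks. Take $x\le y$. Since $\Phi$ is monotone, $f_\theta(x)\le f_\theta(y)$ is immediate unless $\Phi(x)=\Phi(y)=1$. In that case the same term has score $1$ on both inputs. Its high blocks in $x$ remain high in $y$, so $j(x)=j(y)$. The inequality now follows from the monotonicity of $b_\theta$. Thus $f_\theta$ is monotone.

\textbf{Soundness.} Let $\mathcal E_s$ be the set of $s$-edges between weights $h$ and $h+1$. There are $\binom{m+1}{h+1}$ central blocks, and
\[
\frac{|\mathcal E_s|}{\binom{m+1}{h+1}}=\frac{\binom{m-1}{h}}{\binom{m+1}{h+1}}=\frac{(h+1)(m-h)}{(m+1)m}\ge\frac14.
\]
Suppose that a $\beta$ fraction of $\mathcal E_s$ is falling. These edges are disjoint, and $b_\theta$ violates each of them.

The values $\Phi(x)$ and $j(x)$ depend only on which blocks are low, central, or high. So the set $\{x:\Phi(x)=1\}$ splits into classes, in each of which block $j(x)$ ranges over all central blocks and everything else is fixed. On each class, $f_\theta$ is a copy of $b_\theta$. A monotone function must therefore differ from $f_\theta$ on at least a $\beta/4$ fraction of each class. Hence $\dist(f_\theta)\ge c_1\beta/4$.

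Set $\eps_0=c_1\beta/5$. Running an $\eps_0$-$\IPP$ for monotonicity on $f_\theta$ gives a protocol for the problem in Theorem~\ref{thm:core}, with the same $q$ and $Q$. That theorem completes the proof.
\end{proof}

\section{Applications}
\label{sec:app}

\subsection{The cost of a polynomial saving}

Fix a constant proximity parameter $\eps\le\eps_0$. Note that $\eps_0\le\beta/3$. Theorems~\ref{thm:rob-ub}, \ref{thm:core}, \ref{thm:mono-ub}, and~\ref{thm:mono-lb} give the following.

\begin{corollary}
Fix $c\in(0,1/2)$.
\begin{enumerate}
\item To verify monotonicity with $n^{1/2-c}$ queries, the honest prover needs $\exp(\Omega(n^c/\log^2n))$ queries, and $\exp(O(n^c\log^3n))$ suffice.
\item To verify robustness with $n^{1-c}$ queries, the honest prover needs $\exp(\Omega(n^c/\log^2n))$ queries, and $\exp(O(n^c))$ suffice. This holds for all $c\in(0,1)$.
\end{enumerate}
\end{corollary}

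\subsection{Auditing the adversarial error rate}

Let $\mathrm{adv}(\theta)$ be the fraction of inputs $x$ that have a neighbor $y$ with $\theta(x)\theta(y)=-1$. This is the average of a Boolean rule, so the protocols of~\cite{CMP26} apply to it. Each evaluation of the rule takes $n+1$ model queries, however, and the auditor pays this factor in full. It cannot be passed on to the model owner.

\begin{corollary}
Every protocol that is complete when $\mathrm{adv}(\theta)=0$ and sound when $\mathrm{adv}(\theta)\ge\beta$ satisfies $q\log(Q+n)=\Omega(n/\log^2n)$. In particular, if the owner makes polynomially many queries, then the auditor makes $\Omega(n/\log^3n)$.
\end{corollary}

\begin{proof}
If a $\beta$ fraction of all $s$-edges is falling, then $\mathrm{adv}(\theta)\ge\beta$. Apply Theorem~\ref{thm:core}.
\end{proof}

\begin{remark}[Reusable audit sets]
In~\cite{CMP26}, the owner may evaluate the model once, on a set selected by a public random value, and then serve many auditors. This does not avoid our bounds. The public value can be treated as the verifier's first message, and the owner's one-time evaluations count toward $Q$.
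\end{remark}

\section*{AI disclosure}

The results, proofs, and text of this paper were produced by an AI system (Claude). They have not been checked by a human referee or a proof assistant.

\end{document}
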